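# Radiative transfer from the Helmholtz equation in a random medium, at fixed frequency and without absorption

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the high-frequency Helmholtz equation in dimension $d\ge2$. The medium has a smooth background and weak random fluctuations at the scale of the wavelength, and it may be any fixed number of mean free paths thick. We prove that, with overwhelming probability, there is a resonance-free strip in which the optimal non-trapping resolvent estimate holds. We then prove that the Wigner measure of the outgoing solution, at one frequency and for one realization, is the solution of the stationary radiative transfer equation. Castella's radiation condition at a point source also persists. The background may trap rays, provided the disorder can scatter them out.

## 1. Introduction

### 1.1 Setting and results

Let $d\ge2$, let $h>0$ be small, and put
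$$P=-\tfrac{h^2}{2}\Delta-n^2(x)+V(x),\qquad V(x)=\sqrt h\,\sigma(x)\,W(x/h).$$
Here $n^2>0$ and $\sigma$ are smooth and real. For some constant $n_\infty^2>0$, both $n^2-n_\infty^2$ and $\sigma$ are supported in an open ball $B_{r_0}$ centred at $0$. No smallness is assumed.

The random field $W$ is real and centred, with $\mathbb E\,W(y)W(y')=\Gamma(y-y')$ and $\Gamma\in\mathscr S(\mathbb R^d)$. It is of one of two types.

* **(G)** $W$ is Gaussian.
* **(B)** $W=\sum_{j\in\mathbb Z^d}W_j$, where the $W_j$ are independent, centred, measurable fields and $|W_j(y)|\le C\,1_{|y-j|\le C}$.

An example of (B) is one smooth bump, with a random sign, placed uniformly in each unit cell. In units of the wavelength, the coupling constant is $\lambda=\sqrt h$ and the sample has diameter of order $\lambda^{-2}$. This is the kinetic scaling.

Let $R_\infty(z)$ be the resolvent $(-\frac{h^2}2\Delta-n_\infty^2-z)^{-1}$, continued holomorphically from $\operatorname{Im}z>0$ to $|z|<n_\infty^2$. A function is *outgoing* if it equals $R_\infty(z)g$ with $g\in L^2_{\rm comp}$. We call $z$ a *resonance* if $(P-z)u=0$ has a nonzero outgoing solution. Otherwise, $R(z)f$ denotes the outgoing solution of $(P-z)u=f$.

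Let $p=|\xi|^2/2-n^2(x)$, with Hamilton field $H_p$ and flow $\Phi_t$. A *ray* is a trajectory in $\mathcal E=\{p=0\}$. It is *trapped* if it is bounded for $t\in\mathbb R$. We use $\hat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, and set
$$\omega_x(d\xi)=(2\pi)^{1-d}\delta(p(x,\xi))\,d\xi,\qquad Kb(x,\xi)=\sigma(x)^2\!\int\hat\Gamma(\xi-\eta)\,b(x,\eta)\,\omega_x(d\eta),\qquad \nu=K1 .$$
The stationary radiative transfer equation with source $m$ is
$$\xi\cdot\nabla_x\mu+\nabla n^2\cdot\nabla_\xi\mu=K^*\mu-\nu\mu+m. \tag{1.1}$$
For a Radon measure $\mu$ on $\mathcal E$, this means $\mu((\nu-H_p-K)a)=m(a)$ for all $a\in C_c^\infty(\mathbb R^{2d})$. The incoming region is $\mathcal I_r=\{|x|>r,\ x\cdot\xi<0\}$.

A point $y$ is *non-refocusing* if, for $\omega_y$-almost every $\xi$, the ray from $(y,\xi)$ never returns to $y$. We assume:

* **(H1)** Either no ray is trapped, or $\hat\Gamma>0$ and every trapped ray meets $\{\sigma\ne0\}$.
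* **(H2)** Every point of $\operatorname{supp}\sigma$ is non-refocusing.

Both hypotheses hold for all $\sigma$ and $\Gamma$ when $n$ is constant.

An event holds *with overwhelming probability* (w.o.p.) if its probability is at least $1-\exp(-h^{-c})$ for some $c>0$ and all small $h$. We say that $X_h\to X$ w.o.p. if, for each $\delta>0$, $|X_h-X|\le\delta$ w.o.p. This implies almost sure convergence along $h=1/j$.

**Theorem 1 (resolvent estimate).** *Assume (H1) and (H2), and let $\chi\in C_c^\infty(\mathbb R^d)$. There are $c,C>0$ such that, w.o.p., $P$ has no resonance in $\Omega_h=[-c,c]+ih[-c,c]$ and*
$$\sup_{z\in\Omega_h}\|\chi R(z)\chi\|_{L^2\to L^2}\le C/h .$$

The power of $h$ is that of the free resolvent.

**Theorem 2 (radiative transfer).** *Assume (H1) and (H2), and consider either of the following problems.*

*(a) Point source. The origin is non-refocusing, $S\in C_c^\infty$, $0\le\alpha_h\to0$, and*
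$$u_h=R(ih\alpha_h)\big[h^{(1-d)/2}S(\cdot/h)\big].$$
*The value $\alpha_h=0$ is allowed. Put $m=\delta_0\otimes|\hat S|^2\omega_0$ and $\mu^{\rm in}=0$.*

*(b) Incident wave. The deterministic functions $u_h^{\rm in}$ solve $(\frac{h^2}2\Delta+n_\infty^2)u_h^{\rm in}=0$, are bounded in $L^2_{\rm loc}$, and have semiclassical measure $\mu^{\rm in}$. Plane waves are an example. Let $Pu_h=0$ with $u_h-u_h^{\rm in}$ outgoing, and put $m=0$.*

*Then (1.1) has exactly one solution $\mu$ on $\mathcal E$ with $\mu=\mu^{\rm in}$ on $\mathcal I_{r_0}$. For every $a\in C_c^\infty(\mathbb R^{2d})$,*
$$\langle \operatorname{Op}(a)u_h,u_h\rangle\to\mu(a)\quad\text{w.o.p.}$$

**Theorem 3 (radiation condition at the source).** *In case (a), let $w_h(x)=h^{(d-1)/2}u_h(hx)$. For every $\psi\in C_c^\infty$,*
$$\langle w_h,\psi\rangle\to\big\langle(-\tfrac12\Delta-n^2(0)-i0)^{-1}S,\psi\big\rangle\quad\text{w.o.p.}$$

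### 1.2 Previous results

*Deterministic media.* When $V=0$, (1.1) is the Liouville equation of Benamou, Castella, Katsaounis and Perthame [BCKP]. They conjectured the radiation condition at the source. Castella [Ca] proved it for smooth non-trapping media, long-range ones included, under a transversality hypothesis.

Bony [Bo] obtained the limit measure under the weaker non-refocusing condition. Such a condition at the source cannot simply be dropped [Bo, KC]. Royer [Ro] allowed trapped rays that meet an absorbing region.

The bound $C/h$ is known for non-trapping potentials of class $C^2$ [RT, CJ]. Here $\nabla V$ has size $h^{-1/2}$, and $V$ is much larger than the perturbative size $h$. For general bounded potentials the known resolvent bounds are exponentially large [KV, Sh]. For a fixed scatterer, polynomial bounds hold outside an exceptional set of frequencies [LSW].

*Random media.* Formal derivations of radiative transfer are classical; see [RPK]. The *time-dependent* linear Boltzmann equation was derived by Spohn [Sp] for short kinetic times and by Erdős and Yau [EY] for all kinetic times. See [LS] for lattice waves, [Ch] for self-averaging, and [ESY] for diffusive times.

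Black, Drogin and Hernández used the noncommutative Khintchine inequality to bound the Dyson series in operator norm [BDH1]. They also described the lattice resolvent with absorption $\operatorname{Im}z\sim\lambda^{2+\kappa}$ [BDH2]. The recent preprint [OA] concerns the spectral type of the infinite lattice model.

A limit theorem with a finite time horizon or positive absorption controls only averages over frequency. It does not exclude a long-lived mode that dominates the solution at the given frequency.

*What is new.* To my knowledge, Theorem 2 is the first derivation of stationary radiative transfer from the full Helmholtz equation at a fixed real frequency without absorption. Theorem 1 appears to be the first non-trapping estimate, and the first resonance-free strip of width comparable to $h$, in this regime. Both statements are new already for constant $n$.

Hypothesis (H1) puts no restriction on the size or stability of the trapped set. So Theorem 1 also shows that a real potential of size $\sqrt h$ removes the effect of trapping on the resolvent. Castella asked whether non-trapping can be dispensed with [Ca, §9.1], and Theorem 3 does this in the presence of disorder.

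We do not obtain rates of convergence, and the number of mean free paths stays fixed as $h\to0$.

### 1.3 Method

There are three steps.

1. Damped versions of the theorems of Castella and Bony, applied at *every* point of the medium, identify the self-energy and the ladder operator in operator norm (§§3–5).
2. The Gaussian variables in $V$ can be replaced by free semicircular variables (§§6–7). We use the intrinsic freeness theorem of [BBH]. Its smallness condition fails here because of forward scattering, but we show that the failure is confined to a negligible number of variables.
3. The resulting operator on Fock space factorizes exactly. The factors are invertible because particles governed by (1.1) escape (§8).

The factorization is in the spirit of Lehner [Le]. Free variables were used as a mean-field model of disorder in [NS].

## 2. Conventions and standard facts

Write $z=E+ih\alpha$ with $E,\alpha$ real, and put
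$$P_0=-\tfrac{h^2}2\Delta-n^2-E,\qquad U(t)=e^{-itP_0/h}.$$
**Limits and $o(1)$ refer to $(h,E,\alpha)\to0$. All bounds, including probability bounds, are uniform for small $(h,E,\alpha)$.** The notation $\tilde O(\cdot)$ allows a fixed power of $\log(1/h)$.

Fix $\chi\in C_c^\infty(B_{r_1};[0,1])$ equal to $1$ on an arbitrarily large ball containing $B_{r_0}$. It suffices to prove Theorem 1 for such $\chi$.

$\operatorname{Op}$ is the semiclassical Weyl quantization. When $a\in C_c^\infty$ and $\operatorname{Op}(a)$ acts on $L^2_{\rm loc}$, we insert spatial cutoffs equal to $1$ near the support of $a$. An operator is *symmetric* if it equals its transpose. For $\phi\in\mathscr S$ we write $\phi_y(x)=h^{-d/2}\phi((x-y)/h)$.

We use the following standard facts; see [Bu] and [Zw, Chapters 5, 10, 14].

**(F1)** For $\chi_1\in C_c^\infty$, $|E|\le n_\infty^2/2$ and $|\alpha|\le1$, we have $\|\chi_1R_\infty(z)\chi_1\|\le C/h$. If $g$ is supported in $B_r$ and is polynomially bounded in $L^2$, then $R_\infty(z)g=O(h^\infty)$ microlocally in $\mathcal I_r$. Indeed, off the diagonal the kernel oscillates in the direction $x-x'$, and $x\cdot(x-x')>0$ when $|x|>|x'|$.

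**(F2)** Two sequences $u,v$ bounded in $L^2_{\rm loc}$ have, after extraction, semiclassical measures $\mu_u,\mu_v$ and a joint measure $\mu_{u,v}$. The joint measure is absolutely continuous with respect to each of the other two. If both sequences have fixed compact support and one is bounded in $H_h^2$, then $\langle\operatorname{Op}(a)u,v\rangle\to\mu_{u,v}(a)$ for all $a\in S(1)$.

**(F3)** Let $a\in S(1)$ be supported in a fixed annulus $0<c_1\le|\xi|\le c_2$. For small $t_0>0$ and $|t|\le2t_0$, the kernel of $U(t)\operatorname{Op}(a)$ is
$$(2\pi h)^{-d}\int e^{i(\varphi(t,x,\xi)-x'\cdot\xi)/h}\,b(t,x,\xi;h)\,d\xi+O(h^\infty).$$
Here $\varphi=x\cdot\xi-t(p-E)+O(t^2)$ is smooth, and $b$ is bounded in $C^\infty$ and supported in $c_1/2\le|\xi|\le2c_2$. The same holds for $U(t)\vartheta(P_0)$ if $\vartheta\in C_c^\infty$ is supported near $0$.

## 3. The transport equation

For $a\in C_c(\mathcal E)$, define
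$$Ja=\int_0^\infty (a\circ\Phi_t)\,\exp\Big(-\int_0^t\nu\circ\Phi_s\,ds\Big)dt .$$
We let measures act on the left, so that $(mJ)(a)=m(Ja)$.

**Lemma 3.1.**

1. *$Ja$ is bounded and continuous on $\mathcal E$.*
2. *On bounded continuous functions on $\mathcal E$, $\|JK\|\le1$ and $\|(JK)^2\|<1$.*
3. *Let $r\ge r_0$, and let $m$ be a finite signed measure on $\mathcal E\cap\{|x|\le r\}$. Then $mJ$ is the only signed Radon measure $\mu$ on $\mathcal E$ that vanishes on $\mathcal I_r$ and satisfies $\mu((\nu-H_p)a)=m(a)$ for all $a\in C_c^\infty$.*

*Proof.* A ray that leaves $\overline B_r$, $r\ge r_0$, never returns. There are $T_1,c>0$ such that $\int\nu\,dt\ge c$ along every ray segment of duration $T_1$ in $\overline B_r$. Otherwise, a limit of midpoints of longer and longer segments would give a trapped ray on which $\nu=0$, contrary to (H1). Hence
$$\exp\Big(-\int_0^t\nu\circ\Phi_s\,ds\Big)\le C_re^{-c_rt}\quad\text{if the ray lies in }\overline B_r\text{ at times }0\text{ and }t. \tag{3.1}$$
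This proves (1).

For (2), note that $JK$ preserves positivity and that $JK1=J\nu=1-q$, where $q=\exp(-\int_0^\infty\nu\circ\Phi_t\,dt)$. The function $q$ is continuous, and it is positive on rays that escape.

We claim that $Kq\ge c\nu$ on $\mathcal E$. If no ray is trapped, all rays escape and the claim follows by compactness. Otherwise $\hat\Gamma>0$. Rays are reparametrized geodesics of the complete metric $n^2dx^2$, so by Hopf–Rinow some ray from each point $x$ leaves $\overline B_{r_0}$. Thus $\int\hat\Gamma(\xi-\eta)q(x,\eta)\,\omega_x(d\eta)>0$, and compactness again gives the claim. Therefore $(JK)^21=J(\nu-Kq)\le1-c$.

For (3), the measure $mJ$ is a solution because $J(\nu-H_p)a=a$ and forward rays from $\overline B_r$ avoid $\mathcal I_r$.

For uniqueness, let $\mu$ be a solution with $m=0$, and enlarge $r$ so that $a$ is supported over $B_r$. Test the equation with the integral defining $Ja$, truncated at time $T$. This gives
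$$\mu(a)=\mu\big((a\circ\Phi_T)\,e^{-\int_0^T\nu\circ\Phi_s\,ds}\big).$$
Points of the support of the integrand with $|x|>r$ belong to $\mathcal I_r$. The other points contribute $O(e^{-cT})$ by (3.1). So $\mu=0$. ∎

## 4. The coherent field

Let $\tau_x=(2\pi)^{-d}(p(x,\cdot)-i0)^{-1}$. This is a distribution in $\xi$ with imaginary part $\omega_x/2$. Define
$$\Sigma=\sigma\operatorname{Op}(\hat\Gamma*\tau)\,\sigma,\qquad Q=P_0-ih\alpha-h\Sigma ,$$
where the convolution is in $\xi$. Then
$$P-z=Q+V+h\Sigma .$$
The symbol $\hat\Gamma*\tau$ belongs to $S(1)$ and is even in $\xi$. So $Q$ is symmetric, and the principal symbol of $\Sigma$ has imaginary part $\nu/2$.

Suppose $u$ is bounded in $L^2_{\rm loc}$, has measure $\mu$, and $Qu\to0$ in $L^2$. Then $\mu$ is supported in $\mathcal E$. For real $a\in C_c^\infty$, the operator $\operatorname{Op}(a)Q-Q^*\operatorname{Op}(a)$ equals $ih\operatorname{Op}(H_pa-\nu a)+o(h)$. Hence
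$$\mu((\nu-H_p)a)=\lim\tfrac2h\operatorname{Im}\langle\operatorname{Op}(a)u,Qu\rangle. \tag{4.1}$$

**Lemma 4.1.** *For $f\in L^2$ supported in $B_{r_1}$, the equation $Qu=f$ has a unique outgoing solution $Mf$, and $\|Mf\|_{H^2_h(B_r)}\le C_rh^{-1}\|f\|$ for every $r$. The operator $G=\chi M\chi$ is symmetric, and*
$$h\|G\|+\|P_0G\|+\|P_0G^*\|\le C. \tag{4.2}$$

*Proof.* We follow the contradiction argument of [Bu]. Take $\chi_1\in C_c^\infty(B_{r_1+1})$ equal to $1$ on $B_{r_1}$. An outgoing solution satisfies $(1-\chi_1)u=-R_\infty[P_0,\chi_1]u$. By (F1) and elliptic regularity,
$$\|u\|_{H_h^2(B_r)}\le C_r\big(\|u\|_{L^2(B_{r_1+2})}+\|f\|\big).$$

If the a priori estimate failed, there would be a sequence with $\|u\|_{L^2(B_{r_1+2})}=1$ and $f=o(h)$. Its measure is nonzero by (F2), vanishes on $\mathcal I_{r_1}$ by (F1), and satisfies (4.1) with right side zero. This contradicts Lemma 3.1(3).

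Existence follows from the Fredholm alternative. We have $G=(1+\chi R_\infty\chi\,\mathcal V_0)^{-1}\chi R_\infty\chi$ with $\mathcal V_0=n_\infty^2-n^2-h\Sigma$, so $G$ is symmetric. Thus $G^*=\overline G$. Finally,
$$P_0G=\chi^2+[P_0,\chi]M\chi+h(\Sigma+i\alpha)G,$$
which gives (4.2). ∎

The next lemma is a version of the results of [Ca, Bo, Ro] that is uniform in the position of the source. Below, $\|\cdot\|_*$ is a sufficiently strong Schwartz norm.

**Lemma 4.2.** *Uniformly for $y\in\operatorname{supp}\sigma\cup\{0\}$,*
$$|\langle G\phi_y,\psi_y\rangle|\le C\|\phi\|_*\|\psi\|_*,\qquad \|\sqrt h\,M\chi\phi_y\|_{H_h^2(B_r)}\le C_r\|\phi\|_* . \tag{4.3}$$
*If $y\to y_0$ and $y_0$ is non-refocusing, then*
$$\langle G\phi_y,\psi_y\rangle\to\tau_{y_0}(\hat\phi\,\overline{\hat\psi}), \tag{4.4}$$
*and $\sqrt hM\chi\phi_y$ has measure $m_\phi J$, where $m_\phi=\delta_{y_0}\otimes|\hat\phi|^2\omega_{y_0}$.*

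*Proof. Step 1: short times.* Take $\beta\in C_c^\infty(\mathbb R^d\setminus0)$ equal to $1$ near all the spheres $\{p(x,\cdot)=0\}$. Put
$$\phi^1=\beta(D)\phi,\qquad\phi^2=(p(y,D)-E)^{-1}(1-\beta(D))\phi .$$
In (F3), integrate by parts in $\xi$ when $|x-x'|\le c|t|$, and use the trivial bound otherwise. This shows that the kernel of $U(t)\beta(hD)$ is $O(h^{-d}\langle t/h\rangle^{-2}\langle(x-x')/h\rangle^2)$. Hence
$$|\langle U(t)\phi^1_y,\psi_y\rangle|\le C\langle t/h\rangle^{-2}\|\phi\|_*\|\psi\|_*,\qquad|t|\le2t_0. \tag{4.5}$$
For fixed $s$, rescaling and Duhamel's formula give
$$\langle U(hs)\phi_y^1,\psi_y\rangle\to\langle e^{-isp(y_0,D)}\phi^1,\psi\rangle. \tag{4.6}$$

For $f\in C([0,t_0])$, let $I_f=h^{-1/2}\int_0^{t_0}f(t)U(t)\phi_y^1\,dt$. By (4.5), $\|I_f\|\le C\|\phi\|_*$. For real $a\in C_c^\infty$,
$$\langle\operatorname{Op}(a)I_f,I_f\rangle=\frac1h\iint f(t)\overline{f(t')}\,\big\langle U(t-t')\phi_y^1,\;U(-t')\operatorname{Op}(a)U(t')\phi_y^1\big\rangle\,dt\,dt'.$$
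By Egorov's theorem, the second vector is $\psi_y+O(h^\infty)$ with a profile $\psi$ that tends to $(a\circ\Phi_{t'})(y_0,D)\phi^1$ in $\mathscr S$, uniformly in $t'$. Substitute $t=t'+hs$ and use (4.5), (4.6) and dominated convergence. We find that
$$I_f\ \text{ has measure }\ \int_0^{t_0}|f(t)|^2\,(\Phi_t)_*m_\phi\,dt. \tag{4.7}$$

*Step 2: an approximate solution.* Take $\theta\in C_c^\infty([0,t_0))$ with $\theta(0)=1$, and put $v=\chi\,(iI_\theta+\sqrt h\,\phi_y^2)$. We have
$$P_0\,iI_\theta=\sqrt h\,\phi_y^1+hI_{\theta'},\qquad P_0\phi_y^2=(\phi-\phi^1)_y+O_{L^2}(h\|\phi\|_*).$$
Consequently
$$Qv=\sqrt h\,\chi\phi_y+hg,\qquad \|v\|_{H_h^2}+\|g\|\le C\|\phi\|_*,\qquad \operatorname{supp}g\subset B_{r_1},$$
where
$$g=\chi I_{\theta'}+\big(h^{-1}[P_0,\chi]-(\Sigma+i\alpha)\chi\big)iI_\theta+O(\sqrt h).$$
Define
$$\pi_\pm=\int_0^{t_0}(\Phi_{\pm t})_*(\delta_{y_0}\otimes\omega_{y_0})\,dt .$$
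By (4.7), all semiclassical measures of $v$ and $g$ are absolutely continuous with respect to $\pi_+$.

By (4.5) and (4.6), $h^{-1/2}\langle v,\chi\psi_y\rangle$ is $O(\|\phi\|_*\|\psi\|_*)$ and tends to
$$i\int_0^\infty\langle e^{-isp(y_0,D)}\phi^1,\psi\rangle\,ds+\langle p(y_0,D)^{-1}(\phi-\phi^1),\psi\rangle=\tau_{y_0}(\hat\phi\,\overline{\hat\psi}).$$

*Step 3: returning waves.* We have $\sqrt hM\chi\phi_y=v-w$ with $w=hMg$. Lemma 4.1 gives the second bound in (4.3).

Construct $\tilde v,\tilde g$ in the same way from $\bar\psi$. By the symmetry of $Q$,
$$h^{-1/2}\langle w,\chi\psi_y\rangle=\int g\,\tilde v-\int w\,\tilde g. \tag{4.8}$$
This gives the first bound in (4.3).

Let $\mathcal R$ be the union of the forward rays from $y_0$, and pass to a subsequence along which all measures exist. The measure $\mu_g$ is carried by $\mathcal R$. By (4.1) and Lemma 3.1(3), $\mu_w=(2\operatorname{Im}\mu_{w,g})J$, so $\mu_w$ is carried by $\mathcal R$ too.

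By time reversal, the complex conjugates of $\tilde v$ and $\tilde g$ have measures that are absolutely continuous with respect to $\pi_-$. If $t>0$ and $\Phi_{-t}(y_0,\xi)\in\mathcal R$, then the ray from $(y_0,-\xi)$ returns to $y_0$. Thus $\pi_-(\mathcal R)=0$. By (F2), both terms in (4.8) tend to zero. This proves (4.4).

*Step 4: the measure.* For $u=\sqrt hM\chi\phi_y$, (4.3) and (4.4) show that the right side of (4.1) is
$$\lim2\operatorname{Im}\langle G\phi_y,(a(y_0,D)\phi)_y\rangle=m_\phi(a).$$
Now apply Lemma 3.1(3). ∎

## 5. Self-energy and ladder operator

Define
$$\mathcal C(B)=\mathbb E[VBV],\qquad\mathcal T(B)=\mathcal C(G^*BG).$$
The map $\mathcal C$ multiplies kernels by $h\sigma(x)\sigma(x')\Gamma((x-x')/h)$. Both maps are completely positive, and $\|\mathcal C(B)\|\le Ch\|B\|$.

By Schur's test, a kernel bounded by $h^{-d}F((x-x')/h)$ defines an operator of norm at most $\|F\|_{L^1}$. In particular, $\operatorname{Op}(Kb)$ is defined for bounded continuous $b$ on $\mathcal E$, and
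$$\|\operatorname{Op}(Kb)\|\le C\sup|b|. \tag{5.1}$$
By approximation, (F2) remains valid for the symbols $Kb$.

**Proposition 5.1.**

1. *$\|\mathcal C(G)-h\Sigma\|=o(h)$.*
2. *For $a\in S(1)$ and fixed $k\ge1$, $\ \mathcal T^k(\operatorname{Op}(a))=\operatorname{Op}\big((KJ)^k(\chi^2a)\big)+o(1)$ in norm.*
3. *There are $C,c>0$ such that $\|\mathcal T^k\|=\|\mathcal T^k(1)\|\le Ce^{-ck}$ for all $k\ge0$.*

*Proof.* We treat two cases together.

* $B=G$. Put $\tau^B=\tau$.
* $B=hG^*AG$, where $A=\operatorname{Op}(a)+o(1)$ and $a$ is in $S(1)$ or of the form $Kb$. Put $\tau_x^B=J(\chi^2a)(x,\cdot)\,\omega_x$.

In both cases, Lemma 4.2, (H2) and polarization give
$$|\langle B\phi_y,\psi_y\rangle|\le C\|\phi\|_*\|\psi\|_*,\qquad\langle B\phi_y,\psi_y\rangle\to\tau^B_{y_0}(\hat\phi\,\overline{\hat\psi}) \tag{5.2}$$
when $y\to y_0$ in $\operatorname{supp}\sigma$. We claim that
$$h^{-1}\mathcal C(B)=\operatorname{Op}(\sigma^2\,\hat\Gamma*\tau^B)+o(1). \tag{5.3}$$

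Let $\rho\in C_c^\infty$ be real, even and equal to $1$ near $0$. For large $\kappa$, put $\rho_\kappa=\rho(\cdot/\kappa)$ and $\Psi=\rho_\kappa(hD)$. On the range of $1-\Psi$, the quadratic form of $P_0$ is at least $c\kappa^2$. Also $[P_0,\Psi]=O(h)$. So
$$\|(1-\Psi)v\|\le C\kappa^{-2}(\|P_0v\|+h\|v\|).$$
With (4.2), this gives $\|B-\Psi B\Psi\|\le C\kappa^{-2}$ in both cases.

Let $\check\rho_\kappa$ be the inverse Fourier transform of $\rho_\kappa$. The kernel of $\Psi B\Psi$ satisfies
$$h^d(\Psi B\Psi)(x,x-h\zeta)=\big\langle B(\check\rho_\kappa(\cdot+\zeta))_x,(\check\rho_\kappa)_x\big\rangle .$$
By (5.2), this is bounded by a polynomial in $\zeta$. For each $\zeta$, it converges to $\tau_x^B(e^{i\zeta\cdot\xi}\rho_\kappa^2)$. The convergence is uniform for $x\in\operatorname{supp}\sigma$, because (5.2) allows $y$ to vary and the limit is continuous in $x$.

Multiply by $\sigma(x)\sigma(x-h\zeta)\Gamma(\zeta)$, and use Schur's test and dominated convergence. We obtain
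$$h^{-1}\mathcal C(\Psi B\Psi)=\operatorname{Op}\big(\sigma^2\,\hat\Gamma*(\rho_\kappa^2\tau^B)\big)+o(1).$$
As $\kappa\to\infty$, $(1-\rho_\kappa^2)\tau^B\to0$ in $S(1)$. This proves (5.3).

The first case gives (1). The second gives (2) by induction, since $\chi^2Kb=Kb$.

By (2) and (5.1),
$$\limsup\|\mathcal T^k(1)\|\le C\sup|(JK)^{k-1}J\chi^2|.$$
By Lemma 3.1, the right side is finite for every $k$ and less than $1/2$ for some fixed $k$. Submultiplicativity gives (3). ∎

## 6. A weight

Put
$$\Lambda=(P_0^2+h^2)^{-1/4},\qquad X=\Lambda V\Lambda .$$
Then $\|\Lambda\|\le h^{-1/2}$. By (4.2), $\Lambda^{-2}G$ and $G\Lambda^{-2}$ are uniformly bounded. Complex interpolation gives
$$G=\Lambda Y\Lambda,\qquad\|Y\|\le C. \tag{6.1}$$

**Lemma 6.1.** *There is an operator $N\ge0$ such that $\Lambda^2\le N+C$, $N$ is a function of $P_0$, and, for $x,x'\in B_{r_1}$,*
$$|N(x,x')|\le C\log(1/h)\,h^{-d}\langle(x-x')/h\rangle^{-(d-1)/2}.$$
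*Consequently $\|\mathcal C(\Lambda^2)\|=\tilde O(h)$, and $\|\Lambda\phi_0\|=\tilde O(1)$ for $\phi\in C_c^\infty$.*

*Proof.* Choose $0\le\rho\in\mathscr S(\mathbb R)$ with $\rho\ge1$ on $[-1,1]$ and $\operatorname{supp}\hat\rho\subset(-t_0,t_0)$. Choose $\vartheta\ge0$ as in (F3), equal to $1$ on $[-c,c]$. Then
$$N=\sum_{j\in\mathbb Z,\ |j|\le c/h}\frac1{h\langle j\rangle}\,\rho(P_0/h-j)\,\vartheta(P_0)$$
satisfies $\Lambda^2\le N+C$.

It remains to show that $\rho(P_0/h-j)\vartheta(P_0)$ has kernel $O(h^{1-d}\langle(x-x')/h\rangle^{-(d-1)/2})$. This is the usual spectral cluster estimate, and we recall its proof.

By (F3), the kernel is $h^{-d}$ times an oscillatory integral in $(t,\xi)$ with phase $\varphi-x'\cdot\xi+tjh$. If $|x-x'|\ge Ct_0$, the phase is non-stationary in $\xi$. Otherwise write $\xi=r\theta$ with $|\theta|=1$. The derivatives of the phase in $t$ and $r$ are
$$E+jh+n^2(x)-r^2/2+O(t),\qquad (x-x')\cdot\theta-tr+O(t^2).$$
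For small $t_0$ there is a single, nondegenerate critical point in $(t,r)$. The critical value is $r(x)\,(x-x')\cdot\theta+O(|x-x'|^2)$, smoothly in $\theta$, where $r(x)^2=2(n^2(x)+E+jh)$. Stationary phase in $(t,r)$ gains a factor $h$. Stationary phase in $\theta$ then gains $\langle(x-x')/h\rangle^{-(d-1)/2}$.

The two consequences follow from the bound $N(x,x')=\tilde O(h^{-d})$, by Schur's test and by direct integration. ∎

## 7. Comparison with the free model

### 7.1 The free model

Let $\gamma_0\in L^2$ have Fourier transform $\hat\Gamma^{1/2}$, and put $k_x=\sqrt h\,\sigma(x)\gamma_0(x/h-\cdot)$. These functions are real, and $\langle k_x,k_{x'}\rangle=\mathbb E\,V(x)V(x')$.

For real $\gamma\in L^2$, set $V_\gamma(x)=\langle k_x,\gamma\rangle$. Then
$$\|V_\gamma\|_\infty\le C\sqrt h\,\|\gamma\|,\qquad\|V_\gamma\|_2\le Ch^{(d+1)/2}\|\gamma\|. \tag{7.1}$$

Let $\mathcal F=\bigoplus_{k\ge0}(L^2)^{\otimes k}$ be the full Fock space. Given a real orthonormal basis $(e_i)$ of $L^2$, let $l_i\eta=e_i\otimes\eta$. Then $l_i^*l_j=\delta_{ij}$, $\sum l_il_i^*\le1$, and $s_i=l_i+l_i^*$ is a free semicircular family.

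On $L^2(\mathbb R^d)\otimes\mathcal F$, define
$$(\mathcal Lu)(x)=k_x\otimes u(x).$$
Thus $\mathcal L=\sum_iV_{e_i}\otimes l_i$ for every such basis. We identify an operator $B$ on $L^2$ with $B\otimes1$. Then
$$\mathcal L^*B\mathcal L=\mathcal C(B),\qquad\|\mathcal L\|\le C\sqrt h. \tag{7.2}$$

Put $\ell=\Lambda\mathcal L\Lambda$ and $X_{\rm fr}=\ell+\ell^*$. The subscript "fr" always means that $X$ is replaced by $X_{\rm fr}$.

### 7.2 Two theorems on random matrices

Let $H=A_0+\sum_{i\ge1} g_iA_i$ be a finite sum, where the $A_i$ are self-adjoint $D\times D$ matrices, $D\ge2$, and the $g_i$ are independent standard Gaussians. Put
$$\mathsf s^2=\Big\|\sum_{i\ge1} A_i^2\Big\|,\qquad\mathsf v=\sup_{|c|=1}\Big\|\sum_{i\ge1} c_iA_i\Big\|_{HS},\qquad\mathsf s_*=\sup_{|c|=1}\Big\|\sum_{i\ge1} c_iA_i\Big\|,$$
with $c$ real. Our $\mathsf s_*$ is within a factor $\sqrt2$ of the parameter $\sigma_*$ in the references. The constants below are universal.

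**Theorem A** [BBH, Theorem 2.1]. *With probability at least $1-e^{-t^2}$, every point of $\operatorname{sp}H$ is within*
$$C\big((\mathsf v\mathsf s)^{1/2}(\log D)^{3/4}+\mathsf s_*t\big)$$
*of $\operatorname{sp}(A_0\otimes1+\sum A_i\otimes s_i)$.*

**Theorem B** [BH, Theorem 2.6]. *Let $H'=A_0+\sum Z_j$, where the $Z_j$ are finitely many independent, centred, self-adjoint matrices with $\|Z_j\|\le\mathsf r$. Suppose the entries of $H'$ and $H$ have the same covariance. With probability at least $1-De^{-t}$, the Hausdorff distance between their spectra is at most*
$$C\big(\mathsf s_*t^{1/2}+\mathsf r^{1/3}\mathsf s^{2/3}t^{2/3}+\mathsf rt\big).$$

### 7.3 Intrinsic freeness of the potential

**Proposition 7.1.** *There is $c=c(d)>0$ with the following properties.*

1. *$\|\Lambda V_\gamma\Lambda\|\le Ch^c\|\gamma\|$ for real $\gamma\in L^2$.*
2. *Let $A=A^*$ act on a Hilbert space $\mathcal H$, and let $F_1,F_2:\mathcal H\to L^2$. Suppose these operators are deterministic, $\|A\|=\tilde O(1)$ and $\|F_j\|\le C$. Put*
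$$H=A+F_1^*XF_2+F_2^*XF_1 .$$
*Then w.o.p. $\operatorname{sp}H\subset\operatorname{sp}H_{\rm fr}+[-h^c,h^c]$.*

*Proof.* Put $\epsilon=1/(32d^3)$ and $L=h^{-\epsilon d/2}=h^{-1/(64d^2)}$.

*Step 1: finite rank.* Let $\Lambda_0=\Lambda\,1_{P_0\le h^{-\epsilon}}$, so that $\|\Lambda-\Lambda_0\|\le h^{\epsilon/2}$. We have
$$\chi\Lambda_0^2\chi\le N':=\chi\big(N+Ce^{-h^\epsilon P_0}\big)\chi .$$
The kernel of $e^{-h^\epsilon P_0}$ is bounded by a constant times the free heat kernel. With Lemma 6.1, this gives
$$|N'(x,x')|\le CL\,h^{-d}\langle(x-x')/h\rangle^{-(d-1)/2}. \tag{7.3}$$

In particular $\|\chi\Lambda_0\|_{HS}^2\le CLh^{-d}$. So there is an orthogonal projection $\Pi$ of rank at most $h^{-d-3}$ with $\|\chi\Lambda_0(1-\Pi)\|\le h$. Put $\Theta=\chi\Lambda_0\Pi$. Then
$$\|\chi\Lambda-\Theta\|\le2h^{\epsilon/2},\qquad\|\Theta\|\le h^{-1/2},\qquad\Theta\Theta^*\le\chi\Lambda_0^2\chi\le N'.$$

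W.o.p. $\|V\|_\infty\le h^{1/2-\epsilon/4}$. In case (G), this follows from the Gaussian tail bound for the supremum on each unit cube and a union bound. In case (B) it is deterministic. Replacing $\chi\Lambda$ by $\Theta$ therefore changes $X$ by $O(h^{\epsilon/4})$ w.o.p. By (7.1) and (7.2), the same bound holds for $X_{\rm fr}$, and for $\Lambda V_\gamma\Lambda$ when $\|\gamma\|=1$.

We make this replacement and write $A_\gamma=\Theta^*V_\gamma\Theta$. The free operator becomes $\sum A_{e_i}\otimes s_i$. In case (G), the random operator has the law of $\sum g_iA_{e_i}$. Moreover,
$$\Big\|\sum A_{e_i}^2\Big\|=\|\Theta^*\mathcal C(\Theta\Theta^*)\Theta\|\le h^{-1}\|\mathcal C(\Lambda^2)\|=\tilde O(1). \tag{7.4}$$

*Step 2: each direction is small.* For real, bounded $f\in L^2$, positivity gives
$$\|\Theta^*h^{(d+1)/2}f\,\Theta\|_{HS}^2\le h^{d+1}\operatorname{tr}(N'fN'f)=\langle\mathcal Kf,f\rangle, \tag{7.5}$$
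where $\mathcal K(x,x')=h^{d+1}|N'(x,x')|^2$. This kernel is supported in $B_{r_1}\times B_{r_1}$. By (7.3),
$$0\le\mathcal K(x,x')\le CL^2|x-x'|^{1-d}. \tag{7.6}$$

Let $\|\gamma\|=1$ and $f=h^{-(d+1)/2}V_\gamma$, so that $\|f\|_2\le C$. Split $f$ at the height $h^{-1/4}$.

The part where $|f|\le h^{-1/4}$ contributes at most $h^{(d-1)/2-1/4}\le h^{1/4}$ to $\|A_\gamma\|$. Here we use $d\ge2$.

The other part is supported on a set of measure at most $Ch^{1/2}$. The integral of $|x-x'|^{1-d}$ over such a set is at most $Ch^{1/(2d)}$. By (7.5) and Schur's test, we conclude that
$$\|A_\gamma\|\le CLh^{1/(4d)}\|\gamma\|. \tag{7.7}$$
This proves (1).

*Step 3: all but a few directions are small in Hilbert–Schmidt norm.* Put $\delta=h^{1/(16d^2)}$ and $j_0=\lceil\delta^{-2d}\rceil\le2h^{-1/(8d)}$. Split $\mathcal K$ at $|x-x'|=\delta$.

By (7.6), the near part has norm at most $CL^2\delta$. The far part has Hilbert–Schmidt norm at most $CL^2\delta^{1-d}$. So its $(j_0+1)$-st singular value is at most $CL^2\delta^{1-d}j_0^{-1/2}\le CL^2\delta$.

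By (7.5) and (7.1), there is thus a closed subspace of codimension $j_0$ in real $L^2$ on which
$$\|A_\gamma\|_{HS}^2\le CL^2\delta\,\|\gamma\|^2=Ch^{1/(32d^2)}\|\gamma\|^2. \tag{7.8}$$
Choose $(e_i)$ so that the vectors with $i>j_0$ span this subspace. Since $\gamma\mapsto A_\gamma$ has finite rank, we may also arrange that only finitely many $A_{e_i}$ are nonzero.

W.o.p. $|(g_1,\dots,g_{j_0})|\le j_0$. By (7.7), we then have
$$\Big\|\sum_{i\le j_0}g_iA_{e_i}\Big\|+\Big\|\sum_{i\le j_0}A_{e_i}\otimes s_i\Big\|\le Cj_0Lh^{1/(4d)}\le CLh^{1/(8d)}. \tag{7.9}$$
This is a positive power of $h$.

*Step 4: the Gaussian case.* Round the spectrum of $A$ to $h\mathbb Z$. This changes $A$ by at most $h$ and leaves at most $h^{-2}$ eigenvalues.

Apply the corresponding spectral projections to $F_1^*\operatorname{ran}\Pi+F_2^*\operatorname{ran}\Pi$. The images span a subspace of dimension $D\le2h^{-d-5}$ that reduces the modified operator $H$. On its complement, both the random and the free operator equal the rounded $A$. We are thus reduced to $D\times D$ matrices.

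Discard the terms with $i\le j_0$, using (7.9). By (7.4) and (7.8), the remaining matrix has
$$\mathsf s=\tilde O(1),\qquad \mathsf s_*\le\mathsf v\le Ch^{1/(64d^2)}.$$
Apply Theorem A with $t$ a small negative power of $h$. All our modifications are self-adjoint and have norm at most a positive power of $h$, so they move spectra by at most that amount. This proves (2) in case (G).

*Step 5: case (B).* Write $V=\sum V_j$ according to $W=\sum W_j$. Each $V_j$ is $O(\sqrt h)$ and is supported in a ball $\mathcal B_j$ of radius $Ch$. By (7.3),
$$\|\Theta^*V_j\Theta\|\le C\sqrt h\int_{\mathcal B_j}N'(x,x)\,dx\le CL\sqrt h .$$
Apply Theorem B to the $D\times D$ matrix of Step 4, before any terms are discarded. Here $\mathsf r\le CL\sqrt h$, while $\mathsf s$ and $\mathsf s_*$ are bounded by (7.4) and (7.7). Taking $t$ to be a small negative power of $h$ reduces case (B) to case (G). ∎

**Corollary 7.2.** *Let $H$ be as in Proposition 7.1, with $\|H_{\rm fr}^{-1}\|=\tilde O(1)$. Let $F:\mathcal H'\to\mathcal H$ be deterministic, with $\|F\|=\tilde O(1)$. For each $\delta>0$, w.o.p. $H$ is invertible and*
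$$\operatorname{sp}(F^*H^{-1}F)\subset\operatorname{sp}(F^*H_{\rm fr}^{-1}F)+[-\delta,\delta].$$

*Proof.* By the proposition, $\|H^{-1}\|=\tilde O(1)$ w.o.p. So the spectrum on the left lies in a deterministic interval $I$ of length $\tilde O(1)$ centred at $0$.

By Schur complementation, a real number $t$ belongs to this spectrum exactly when
$$H^t=\begin{pmatrix}H&F\\F^*&t\end{pmatrix}$$
is not invertible. If $t\in I$ is at distance at least $\delta/2$ from $\operatorname{sp}(F^*H_{\rm fr}^{-1}F)$, the block inversion formula gives $\|(H_{\rm fr}^t)^{-1}\|=\tilde O(1)$.

Apply the proposition to $H^t$ for all such $t\in h\mathbb Z$, and take a union bound. W.o.p. each of these operators has an inverse of norm $\tilde O(1)$. Then $H^{t'}$ is invertible whenever $|t'-t|\le h$, which proves the claim. ∎

## 8. Solution of the free model

Define
$$T=1+Y\big(X+\Lambda\,\mathcal C(G)\Lambda\big),\qquad Z=G\mathcal L .$$
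For a bounded operator $A$, put $A_\infty=\sum_{k\ge0}\mathcal T^k(A)$. For $f\in L^2$, let $\iota_f:\mathcal F\to L^2\otimes\mathcal F$ be the map $\eta\mapsto f\otimes\eta$.

**Lemma 8.1.** *We have $\|T_{\rm fr}^{-1}\|=\tilde O(1)$ and $\|\Lambda T_{\rm fr}^{-1}Y\Lambda\|\le C/h$.*

*Suppose $\|f\|,\|f'\|=\tilde O(1)$ and $\|A\|\le C$, and put $g=\sqrt h\Lambda f$. Then, in operator norm on $\mathcal F$,*
$$\iota_{f'}^*T_{\rm fr}^{-1}\iota_f=\langle f,f'\rangle+o(1), \tag{8.1}$$
$$(T_{\rm fr}^{-1}\iota_f)^*\,h\Lambda A\Lambda\,(T_{\rm fr}^{-1}\iota_f)=\langle A_\infty g,g\rangle+o(1). \tag{8.2}$$

*Proof.* By (6.1) and (7.2), $\ell^*Y\ell=\Lambda\mathcal C(G)\Lambda$. This gives the exact factorization
$$T_{\rm fr}=(1+Y\ell^*)(1+Y\ell). \tag{8.3}$$

Also $Z^*BZ=\mathcal T(B)$ for every operator $B$ on $L^2$. Hence $\|Z^k\|^2=\|\mathcal T^k(1)\|\le Ce^{-ck}$ by Proposition 5.1. The adjoint of $\mathcal L^*G$ is $\overline G\mathcal L$, the complex conjugate of $Z$. So the powers of $\mathcal L^*G$ satisfy the same bound.

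For $k\ge1$,
$$(Y\ell)^k=Y(\Lambda\mathcal L)Z^{k-1}\Lambda,\qquad(Y\ell^*)^k=Y\Lambda(\mathcal L^*G)^{k-1}(\Lambda\mathcal L)^* .$$
We have $\|\Lambda\mathcal L\|^2=\|\mathcal C(\Lambda^2)\|=\tilde O(h)$ and $\|\Lambda\|\le h^{-1/2}$. So the Neumann series for the inverses of both factors in (8.3) converge, with sums of norm $\tilde O(1)$. Moreover,
$$\Lambda T_{\rm fr}^{-1}Y\Lambda=(1+Z)^{-1}\,G\,(1+\mathcal L^*G)^{-1},$$
which is $O(1/h)$ with no logarithmic loss.

Next, $\ell^*(f\otimes\eta)=\sum_i\Lambda V_{e_i}\Lambda f\otimes l_i^*\eta$. By Proposition 7.1(1), the map $\gamma\mapsto\Lambda V_\gamma\Lambda f$ has norm $O(h^c\|f\|)$. Since $\sum\|l_i^*\eta\|^2\le\|\eta\|^2$, we get
$$\|\ell^*\iota_f\|\le Ch^c\|f\| .$$
Applying this to $f$ and to $Y^*f'$ gives
$$T_{\rm fr}^{-1}\iota_f=(1+Y\ell)^{-1}\iota_f+\tilde O(h^c),\qquad\iota_{f'}^*(1+Y\ell)^{-1}=\iota_{f'}^*+\tilde O(h^c). \tag{8.4}$$
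This proves (8.1).

For (8.2), note that $\sqrt h\Lambda(1+Y\ell)^{-1}\iota_f=(1+Z)^{-1}\iota_g$. Since $A=A_\infty-Z^*A_\infty Z$, we have the identity
$$(1+Z^*)^{-1}A(1+Z)^{-1}=A_\infty(1+Z)^{-1}+(1+Z^*)^{-1}A_\infty-A_\infty .$$
Multiply by $\iota_g^*$ on the left and by $\iota_g$ on the right. By (8.4) with $f'=\sqrt h\Lambda A_\infty^*g$, the first term on the right gives $\langle A_\infty g,g\rangle+o(1)$. So does the second, by taking adjoints. This proves (8.2). ∎

**Proposition 8.2.** *W.o.p. $T$ is invertible, and $R':=\Lambda T^{-1}Y\Lambda$ satisfies $\|R'\|\le C/h$. For deterministic $f,f'$ and $A=A^*$ as in Lemma 8.1, put $u'=\sqrt h\Lambda T^{-1}f$. Then*
$$\langle T^{-1}f,f'\rangle-\langle f,f'\rangle\to0,\qquad\langle Au',u'\rangle-\langle A_\infty g,g\rangle\to0\qquad\text{w.o.p.}$$

*Proof.* For bounded $B=B^*$, consider
$$H=\begin{pmatrix}0&T\\T^*&-B\end{pmatrix},\qquad H^{-1}=\begin{pmatrix}(T^*)^{-1}BT^{-1}&(T^*)^{-1}\\T^{-1}&0\end{pmatrix}.$$
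This has the form required in Proposition 7.1, and $\|H_{\rm fr}^{-1}\|=\tilde O(1)$. When $B=0$, invertibility of $H$ is equivalent to that of $T$. Apply Corollary 7.2 and Lemma 8.1 with three choices.

* Take $B=0$ and $F=\sqrt h\operatorname{diag}(Y\Lambda,\Lambda)$. Then $\|F^*H^{-1}F\|=h\|R'\|$.
* Take $B=0$, and let $F$ be the column vector $(f,f')$. Then $F^*H^{-1}F=2\operatorname{Re}\langle T^{-1}f,f'\rangle$. Replacing $f'$ by $if'$ gives the imaginary part.
* Take $B=h\Lambda A\Lambda$, and let $F$ be the column vector $(f,0)$. Then $F^*H^{-1}F=\langle Au',u'\rangle$. ∎

## 9. Proofs of the theorems

### Proof of Theorem 1

Fix $z$ first. A function $u$ is an outgoing solution of $(P-z)u=\chi f$ exactly when $u=M(\chi f-(V+h\Sigma)u)$. Since $V+h\Sigma=\chi(V+h\Sigma)\chi$, this reduces to
$$\big(1+G(V+h\Sigma)\big)\chi u=Gf. \tag{9.1}$$

Put $T'=1+G(V+\mathcal C(G))$ and $\mathcal D=h\Sigma-\mathcal C(G)$. Recall that $1+AB$ is invertible exactly when $1+BA$ is. So $T'$ is invertible whenever $T$ is. Also $T'\Lambda=\Lambda T$, whence $T'^{-1}G=R'$ and
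$$1+G(V+h\Sigma)=T'(1+R'\mathcal D). \tag{9.2}$$

We have $\|R'\|\le C/h$ w.o.p., and $\|\mathcal D\|=o(h)$ by Proposition 5.1. So there is $c>0$ such that $\|R'\mathcal D\|\le1/2$ w.o.p., uniformly for $|E|,|\alpha|\le c$. On this event $z$ is not a resonance, and
$$\chi R(z)\chi=(1+R'\mathcal D)^{-1}R'=O(1/h). \tag{9.3}$$

By a union bound, this holds w.o.p. at all points of an $h^5$-net of $\Omega_h$. To pass to all of $\Omega_h$, put
$$\rho(z)=\chi R_\infty(z)\chi,\qquad\mathcal V=n_\infty^2-n^2+V,$$
so that $\|\mathcal V\|_\infty\le C$ w.o.p. At the net points,
$$(1+\rho\mathcal V)^{-1}=1-\chi R\chi\,\mathcal V=O(1/h).$$
By (F1) and Cauchy's estimate, $\rho'(z)=O(h^{-2})$. Within distance $h^5$ of a net point, $1+\rho\mathcal V$ therefore stays invertible, and its inverse changes by $O(h)$. Hence $\chi R\chi=(1+\rho\mathcal V)^{-1}\rho$ changes by $O(1)$. ∎

### Proof of Theorem 2

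Let $u^c$ solve the same problem with $Q$ in place of $P-z$. We first check that $u^c$ has a measure $\mu^c$ such that
$$\mu^c((\nu-H_p)a)=m(a),\qquad\mu^c=\mu^{\rm in}\ \text{on }\mathcal I_{r_0}, \tag{9.4}$$
and that $\chi u^c=\sqrt h\Lambda f$ with $\|f\|=\tilde O(1)$.

In case (a), $u^c=\sqrt hMS_0$, and Lemma 4.2 gives $\mu^c=mJ$. We take $f=Y\Lambda S_0$ and use Lemma 6.1.

In case (b), $u^c=(1-\chi)u^{\rm in}+M[P_0,\chi]u^{\rm in}$ is locally bounded in $H_h^2$. Each of its measures satisfies (9.4), by (4.1) and (F1). Lemma 3.1(3) shows that there is only one. Finally, $\|P_0\chi u^c\|=O(h)$ gives $\|\Lambda^{-1}\chi u^c\|=O(\sqrt h)$.

In both cases $u_h=u^c-M(V+h\Sigma)u_h$. By (9.2),
$$\chi u_h=(1+R'\mathcal D)^{-1}u',\qquad u'=\sqrt h\Lambda T^{-1}f .$$
Proposition 8.2 with $A=1$ gives $\|u'\|\le C$ w.o.p. Hence $\|\chi u_h-u'\|\to0$ w.o.p.

We may assume that $a$ is real and that $\chi=1$ near the spatial projection of its support. Proposition 8.2 with $A=\operatorname{Op}(a)$ gives
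$$\langle\operatorname{Op}(a)u_h,u_h\rangle-\sum_{k\ge0}\big\langle\mathcal T^k(\operatorname{Op}(a))\chi u^c,\chi u^c\big\rangle\to0\quad\text{w.o.p.}$$
By Proposition 5.1 and dominated convergence, the sum tends to
$$\mu(a):=\sum_{k\ge0}\mu^c\big((KJ)^ka\big).$$

By Lemma 3.1(2), this defines a positive Radon measure on $\mathcal E$. It satisfies $\mu=\mu^c+(\mu K)J$. By (9.4) and Lemma 3.1(3), it solves (1.1) with the required incoming data.

If $\mu'$ is the difference of two solutions, Lemma 3.1(3) gives $\mu'=(\mu'K)J$. Then $\mu'(a)=(\mu'K)\big((JK)^kJa\big)$ for every $k$. The measure $\mu'K$ is finite, so this tends to $0$ as $k\to\infty$. The solution is therefore unique. ∎

### Proof of Theorem 3

For small $h$, (9.3) gives
$$\langle w_h,\psi\rangle=\langle\chi R\chi\,S_0,\psi_0\rangle=\langle R'S_0,\psi_0\rangle-\langle\mathcal D\,\chi R\chi\,S_0,\;R'^*\psi_0\rangle .$$

The operator $R'=T'^{-1}G$ is symmetric, because $G$, $V$ and $\mathcal C(G)$ are. So $\|R'^*\psi_0\|=\|R'\bar\psi_0\|$. The preceding proof, applied to the sources $S$ and $\bar\psi$, shows that this norm and $\|\chi R\chi S_0\|$ are $O(h^{-1/2})$ w.o.p. Since $\|\mathcal D\|=o(h)$, the second term tends to zero w.o.p.

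The first term equals $\langle T^{-1}Y\Lambda S_0,\Lambda\psi_0\rangle$. By Proposition 8.2, its difference from $\langle GS_0,\psi_0\rangle$ tends to zero w.o.p. By (4.4), $\langle GS_0,\psi_0\rangle\to\tau_0(\hat S\,\overline{\hat\psi})$, which is the stated limit. ∎
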